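# Weak rigidity implies rigidity in finite rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal C$ be a closed abelian monoidal category with objects of finite length and finitely many simple objects. We prove that $\mathcal C$ is rigid if and only if its unit is semisimple and every simple object $S$ admits a nonzero morphism $S\otimes Y\to\mathbf 1$. In particular, every finite r-category with simple unit is rigid, and the duality axiom for fusion categories follows from the fusion rules. Earlier theorems of this kind, by Etingof–Penneys and McRae, require a braiding. Our proof uses matrices of composition multiplicities, which resemble the Eilenberg–Watts matrix calculus of Fuchs, Schaumann and Schweigert.

## 1. Introduction

### The problem

A monoidal category is a *Grothendieck–Verdier category* with dualizing object $K$ if there is an anti-equivalence $D$ with natural isomorphisms
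$$\operatorname{Hom}(X\otimes Y,K)\cong\operatorname{Hom}(Y,DX).$$
It is an *r-category* if one can take $K=\mathbf 1$ [BD]. Such a category has evaluation maps $X\otimes DX\to\mathbf 1$, but it need not have coevaluations.

For a semisimple linear category with simple unit over an algebraically closed field, being an r-category is a condition on the fusion rules. It says that $\mathbf 1$ occurs in $a\otimes b$ with multiplicity $\delta_{b,a^*}$, for some permutation $*$ of the simple objects. This condition is also called *weak rigidity*.

Does weak rigidity imply rigidity when there are finitely many simple objects and the unit is simple? Bakalov and Kirillov left this open for the braided categories arising from modular functors [BK, Remark 5.3.7].

### Previous results

- Huang proved rigidity for the module categories of strongly rational vertex operator algebras, using modular invariance [H1].
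- Etingof and Penneys proved that semisimple **braided** r-categories of moderate growth are rigid [EP, Corollary 1.3]. This answered the question of Bakalov and Kirillov. More generally, they proved that non-negligible objects of moderate growth in braided categories are rigid.
- McRae proved that a locally finite abelian **pivotal braided** r-category with simple unit and finitely many simple objects is rigid [M, Corollary 1.2]. He also proved a version for moderate growth, and deduced Huang's rigidity conjecture for $C_2$-cofinite vertex operator algebras. He attributes the main argument to ChatGPT, prompted by B. Gui.

The proofs in [EP] and [M] use the braiding to produce $n!$ independent morphisms from a non-rigid object. Without a braiding the question has, to my knowledge, remained open even for finite semisimple categories. For example, rigidity of the $G$-crossed categories in [GX, Proposition 10.3] is proved by passing to an auxiliary braided category.

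### New results

An abelian category has *finite rank* if all objects have finite length and there are finitely many isomorphism classes of simple objects. A monoidal category is *closed* if all functors $X\otimes-$ and $-\otimes X$ have right adjoints. There are two main sources of closed categories.

- Every Grothendieck–Verdier category is closed [BD].
- A finite linear category with a bilinear, right exact tensor product is closed, by the Eilenberg–Watts theorem [FSS, Corollary 2.3]. Here *finite* means equivalent to the finite-dimensional modules over a finite-dimensional algebra.

**Theorem A.** *A closed abelian monoidal category $\mathcal C$ of finite rank is rigid if and only if*

1. *the unit $\mathbf 1$ is semisimple, and*
2. *for each simple object $S$ there is an object $Y$ with $\operatorname{Hom}(S\otimes Y,\mathbf 1)\neq0$.*

No braiding, pivotal structure, duality functor or exactness of $\otimes$ is assumed, and condition 2 is one-sided.

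Call an object $Z$ *flat* if $Z\otimes-$ is exact. A *Serre ideal* is a Serre subcategory that is stable under tensoring with arbitrary objects on either side.

**Theorem B.** *Let $\mathcal C$ be a closed abelian monoidal category of finite rank with semisimple unit, in which every object is a quotient of a flat object. If $\mathcal C$ has no Serre ideals other than $0$ and $\mathcal C$, then $\mathcal C$ is rigid.*

The first corollary answers the question above.

**Corollary C.**

1. *For an abelian r-category of finite rank, the following are equivalent: it is rigid; its unit is semisimple; its tensor product is exact.*
2. *An abelian Grothendieck–Verdier category of finite rank with simple unit and dualizing object $K$ is rigid if and only if $K\otimes K\ne0$.*

**Corollary D.** *Let $\mathcal C$ be a finite linear monoidal category over any field, with simple unit and exact bilinear tensor product.*

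1. *$\mathcal C$ is rigid if and only if, for every simple $S$, the unit is a composition factor of some $Y\otimes S\otimes Z$. Thus rigidity depends only on the Grothendieck ring with its basis of simple objects.*
2. *If $\mathcal C$ is semisimple, an individual simple object $S$ has left and right duals if and only if $\mathbf 1$ occurs in some $Y\otimes S\otimes Z$.*

In particular, over an algebraically closed field, every semisimple monoidal category whose Grothendieck ring is a fusion ring is a fusion category. The rigidity condition usually imposed on invertible, unit-normalized solutions of the pentagon equation is therefore automatic.

Corollary C removes both the braiding and the pivotal structure from [M, Corollary 1.2]. Our results do not cover the braided categories of infinite rank treated in [EP] and [M]. In infinite rank the unbraided statement is false (Section 7).

### Method

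Our method resembles the Eilenberg–Watts calculus of [FSS], which treats left exact and right exact functors between finite categories on the same footing. Both are described by matrix elements, and composition becomes a categorified matrix multiplication [FSS, Theorem 3.2 and Corollaries 3.6, 3.7]. This description uses only the underlying linear categories, so it is available before duals are known to exist.

Rigidity is a comparison of two such functors. An object $X$ has a dual when the canonical map from the right exact functor $[X,\mathbf 1]\otimes-$ to the left exact internal Hom functor $[X,-]$ is invertible.

We attach to each functor a matrix of composition multiplicities. For left or right exact functors, composition then satisfies an inequality. The new observation is that the *image* of a map from a right exact functor to a left exact functor satisfies the opposite inequality. Together, the two inequalities produce a matrix commutator with nonnegative entries, and taking traces shows that it vanishes.

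### Conventions

We suppress associators and unit constraints. A *dual pair* $(X,Y)$ consists of morphisms $e:X\otimes Y\to\mathbf 1$ and $\eta:\mathbf 1\to Y\otimes X$ satisfying the two zigzag identities. It gives natural isomorphisms
$$\operatorname{Hom}(U\otimes Y,V)\cong\operatorname{Hom}(U,V\otimes X),\tag{1}$$
and each of $X,Y$ determines the other up to isomorphism. A category is *rigid* if every object is the first member of a dual pair and also the second member of a dual pair.

In Sections 2–5, $\mathcal C$ is a nonzero closed abelian monoidal category of finite rank. Its tensor product is then additive and right exact in each variable.

## 2. Matrices of functors

For an object $V$, let $|V|$ be the column vector of its composition multiplicities. Inequalities between vectors or matrices are entrywise.

For an additive functor $F:\mathcal C\to\mathcal C$, define a nonnegative square matrix $M_F$ by
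$$M_F|a|=|F(a)|\qquad(a\text{ simple}).$$
For a finite category over an algebraically closed field, the $(c,a)$ entry equals both $\dim\operatorname{Hom}(P_c,Fa)$ and $\dim\operatorname{Hom}(Fa,E_c)$, where $P_c$ and $E_c$ are the projective cover and injective hull of $c$. These are dimensions of the matrix elements of [FSS] for left exact and right exact $F$, respectively. We prove what we need directly.

**Lemma 2.1.** *Let $F$ be additive and let $V$ be any object.*

(a) *If $F$ is left exact or right exact, then $|FV|\le M_F|V|$.*

(b) *If $F$ preserves monomorphisms and epimorphisms, then $|FV|\ge M_F|V|$.*

*In particular, equality holds if $F$ is exact.*

*Proof.* Let $0\to U\to V\to W\to0$ be exact. In case (a), the sequence $FU\to FV\to FW$ is exact in the middle, so $|FV|\le|FU|+|FW|$. In case (b), its first map is a monomorphism, its second is an epimorphism, and their composite is zero. Hence $|FV|\ge|FU|+|FW|$. Both claims follow by induction on length. ∎

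The graph of a nonnegative square matrix $T$ has an edge $a\to c$ when $T_{ca}>0$. The matrix is *irreducible* if this graph is strongly connected. The next lemma is a standard fact about positive commutators; compare [BDFRZ].

**Lemma 2.2.** *Let $M,N$ be nonnegative $n\times n$ matrices with $M+N$ irreducible. If $MN\le NM$ or $NM\le MN$, then $MN=NM$.*

*Proof.* By symmetry, assume that $C=NM-MN\ge0$. Put $T=M+N$. Then $C=NT-TN$, so $\operatorname{tr}(CT^k)=0$ for all $k\ge0$. By irreducibility, all entries of $P=\sum_{k=0}^{n-1}T^k$ are strictly positive. Thus
$$0=\operatorname{tr}(CP)=\sum_{a,c}C_{ac}P_{ca}$$
forces $C=0$. ∎

We write $N_b$ for the matrix of the functor $-\otimes b$. By Lemma 2.1(a),
$$|V\otimes b|\le N_b|V|\quad\text{for all }V,b.\tag{2}$$

## 3. Internal Homs and flat objects

Let $[X,-]$ be the right adjoint of $X\otimes-$. It is left exact. Write $\mathrm{ev}:X\otimes[X,Z]\to Z$ for the counit, and put
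$$X'=[X,\mathbf 1].$$
Let
$$m^{X,Z}_b:[X,Z]\otimes b\longrightarrow[X,Z\otimes b]$$
be the morphism adjoint to $\mathrm{ev}\otimes\mathrm{id}_b$. It is natural in $X$, $Z$ and $b$, so it respects direct sums in each of them. It satisfies
$$m^{X,Z}_{\mathbf 1}=\mathrm{id},\qquad m^{X,Z}_{a\otimes b}=m^{X,Z\otimes a}_b\circ(m^{X,Z}_a\otimes\mathrm{id}_b).\tag{3}$$
Indeed, both sides of the second identity are adjoint to $\mathrm{ev}\otimes\mathrm{id}_a\otimes\mathrm{id}_b$.

The following criterion is standard.

**Lemma 3.1.** *If $m=m^{X,\mathbf 1}_X:X'\otimes X\to[X,X]$ is invertible, then $(X,X')$ is a dual pair.*

*Proof.* Let $e:X\otimes X'\to\mathbf 1$ be the counit, and let $u:\mathbf 1\to[X,X]$ be adjoint to $\mathrm{id}_X$. Put $\eta=m^{-1}u$. Taking adjoints in $m\eta=u$ gives
$$(e\otimes\mathrm{id}_X)(\mathrm{id}_X\otimes\eta)=\mathrm{id}_X.$$
Let $z=(\mathrm{id}_{X'}\otimes e)(\eta\otimes\mathrm{id}_{X'})$ be the other zigzag. The identity just proved and the interchange law give $e\circ(\mathrm{id}_X\otimes z)=e$. Hence $z=\mathrm{id}_{X'}$ by adjunction. ∎

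For any $X$ and any **flat** $Z$, define an additive functor
$$I^{X,Z}(a)=\operatorname{im}\bigl(m^{X,Z}_a\bigr).$$
Note that $I^{X,Z}(\mathbf 1)=[X,Z]$ and $I^{\mathbf 1,Z}\cong Z\otimes-$.

**Lemma 3.2.** *The functor $I=I^{X,Z}$ preserves monomorphisms and epimorphisms. For all $a,b$, the object $I(a\otimes b)$ is a quotient of $I(a)\otimes b$.*

*Proof.* The functor $I$ is a quotient of the right exact functor $[X,Z]\otimes-$, so it preserves epimorphisms. It is also a subfunctor of $[X,Z\otimes-]$, which is left exact because $Z$ is flat. So it preserves monomorphisms.

Factor $m^{X,Z}_a=\iota\pi$ through its image $I(a)$. The morphism $\pi\otimes\mathrm{id}_b$ is an epimorphism. By (3), $I(a\otimes b)$ is therefore the image of $m_b^{X,Z\otimes a}\circ(\iota\otimes\mathrm{id}_b)$, whose source is $I(a)\otimes b$. ∎

Let $\Gamma$ be the directed graph on the simple objects with an edge $a\to c$ whenever $c$ is a composition factor of

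- $a\otimes b$ for some $b$, or
- $I^{X,Z}(a)$ for some $X$ and some flat $Z$.

The next proposition is the main step.

**Proposition 3.3.** *Suppose that $\mathbf 1$ is semisimple and $\Gamma$ is strongly connected. Let $Z$ be flat.*

(a) *The morphism $m^{X,Z}_b$ is a monomorphism for all $X,b$.*

(b) *The object $[X,Z]$ is flat for all $X$. In particular, every $X'$ is flat.*

(c) *Every exact sequence $0\to U\to Z\to W\to0$ stays exact after applying $-\otimes b$, for any $b$. The objects $U$ and $W$ are flat.*

*Proof.* Put $Y=[X,Z]$ and $I=I^{X,Z}$. We prove (a) together with the equality
$$|Y\otimes b|=N_b|Y|.\tag{4}$$

Both assertions pass to direct summands of $X$, $Z$ and $b$. For (4), this is because the inequality (2) holds for each summand separately. We may therefore enlarge $X,Z,b$ by adding direct summands, keeping $Z$ flat. Since $\Gamma$ has finitely many edges, we can arrange that all of them occur in the graph of $M_I+N_b$. This matrix is then irreducible.

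For every simple $a$ we have
$$M_IN_b|a|\;=\;M_I|a\otimes b|\;\le\;|I(a\otimes b)|\;\le\;|I(a)\otimes b|\;\le\;N_b|I(a)|\;=\;N_bM_I|a|.\tag{5}$$
The first inequality is Lemma 2.1(b), which applies by Lemma 3.2. The second is the last assertion of Lemma 3.2. The third is (2).

Thus $M_IN_b\le N_bM_I$. By Lemma 2.2, equality holds throughout (5). By additivity it holds for every semisimple $a$, and in particular for $a=\mathbf 1$. This gives
$$|I(b)|=|Y\otimes b|=N_b|Y|.$$
The second equality is (4). The first shows that the epimorphism $Y\otimes b\to I(b)$ is invertible, which proves (a).

(b) By (a), the right exact functor $[X,Z]\otimes-$ is isomorphic to $I^{X,Z}$. It therefore preserves monomorphisms and is exact.

(c) Taking $X=\mathbf 1$ in (4) and using (2), we get
$$|Z\otimes b|=N_b|U|+N_b|W|\ge|U\otimes b|+|W\otimes b|.$$
Since $U\otimes b\to Z\otimes b\to W\otimes b\to0$ is exact, its first map must be a monomorphism. We obtain a short exact sequence of functors
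$$0\to U\otimes-\to Z\otimes-\to W\otimes-\to0.$$
As a subfunctor of $Z\otimes-$, the functor $U\otimes-$ preserves monomorphisms, so it is exact. The $3\times3$ lemma now shows that $W\otimes-$ is exact. ∎

## 4. Proof of Theorem B

**Step 1: the tensor product is exact.** Fix a simple object $a$. Let $\mathcal J$ be the Serre subcategory of objects whose composition factors can all be reached from $a$ in $\Gamma$, allowing the empty path.

Let $c\in\mathcal J$ be simple and let $b$ be any object. Then $c\otimes b\in\mathcal J$ by the definition of $\Gamma$. Choose an epimorphism $Z\to b$ with $Z$ flat. Then $b\otimes c$ is a quotient of $Z\otimes c\cong I^{\mathbf 1,Z}(c)$, so $b\otimes c\in\mathcal J$ as well. By right exactness, $\mathcal J$ is a Serre ideal. It is nonzero, so $\mathcal J=\mathcal C$.

Hence $\Gamma$ is strongly connected, and Proposition 3.3 applies. Every object is a quotient of a flat one, so every object is flat by part (c). Part (c) then also shows that every functor $-\otimes b$ is exact.

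**Step 2: duals on one side.** Fix $X$ and put $F=[X,-]$. Let $B$ be the direct sum of $X$ and one copy of each simple object. Put $N=N_B$, and let $L$ be the matrix of $B\otimes-$.

Exactness and associativity of $\otimes$ give $LN=NL$. The matrix $L+N$ is irreducible, because the simple objects reachable from a given one in its graph generate a nonzero Serre ideal.

Let $a$ be simple. It is flat, so $m^{X,a}_B:F(a)\otimes B\to F(a\otimes B)$ is a monomorphism by Proposition 3.3(a). Since $-\otimes B$ is exact and $F$ is left exact, Lemma 2.1 gives
$$NM_F|a|\;=\;|F(a)\otimes B|\;\le\;|F(a\otimes B)|\;\le\;M_FN|a|.\tag{6}$$
Consequently $N(M_F+L)\le(M_F+L)N$. The matrix $M_F+L+N$ is irreducible, so Lemma 2.2 gives equality here, and hence throughout (6).

Thus $m^{X,a}_B$ is invertible for every simple $a$. Since $\mathbf 1$ is semisimple, $m^{X,\mathbf 1}_B$ is invertible. So is its direct summand $m^{X,\mathbf 1}_X$. By Lemma 3.1, $(X,X')$ is a dual pair.

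**Step 3: duals on the other side.** By Step 1, the category $\mathcal C$ with the reversed tensor product also satisfies the hypotheses of the theorem. Step 2 applied to it shows that every object is the second member of a dual pair in $\mathcal C$. Hence $\mathcal C$ is rigid. ∎

## 5. Proof of Theorem A

### Necessity

The following lemma adapts the usual proof that the unit of a rigid abelian category is semisimple; compare [EGNO, §4.3].

**Lemma 5.1.** *If $\otimes$ is exact and $X\mapsto X'$ is an anti-equivalence, then $\mathbf 1$ is semisimple.*

*Proof.* Let $j:U\to\mathbf 1$ be a monomorphism, and let $q:\mathbf 1\to U'$ be its adjoint. Then $\mathrm{ev}\circ(\mathrm{id}_U\otimes q)=j$, so $\mathrm{id}_U\otimes q$ is a monomorphism. By exactness,
$$qj=(j\otimes\mathrm{id}_{U'})(\mathrm{id}_U\otimes q):U\to U'$$
is also a monomorphism. The objects $U$ and $U'$ have the same length, so $qj$ is invertible and $j$ splits. ∎

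A rigid category satisfies the hypotheses of Lemma 5.1, which gives condition 1. The evaluation of a nonzero object is nonzero by the zigzag identity, which gives condition 2.

### Sufficiency

Assume conditions 1 and 2. Every nonzero object has a simple quotient, so condition 2 and right exactness give
$$X\ne0\ \Longrightarrow\ X'\neq0.\tag{7}$$

**Step 1: components.** This step can be skipped if the unit is simple.

Write $\mathbf 1=\bigoplus_i\mathbf 1_i$ with each $\mathbf 1_i$ simple. On $\operatorname{End}(\mathbf 1)$, tensor product agrees with composition. Applying this to the projections gives $\mathbf 1_i\otimes\mathbf 1_i\cong\mathbf 1_i$, and $\mathbf 1_i\otimes\mathbf 1_j=0$ for $i\ne j$. Therefore
$$\mathcal C=\bigoplus_{i,j}\mathcal C_{ij},\qquad\mathcal C_{ij}=\mathbf 1_i\otimes\mathcal C\otimes\mathbf 1_j.$$
The product $\mathcal C_{ij}\otimes\mathcal C_{kl}$ is zero for $j\ne k$ and lies in $\mathcal C_{il}$ for $j=k$.

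For $X\in\mathcal C_{ij}$ and $Y\in\mathcal C_{kl}$, it follows that $\operatorname{Hom}(X\otimes Y,\mathbf 1)=0$ unless $(k,l)=(j,i)$. Hence $X'\in\mathcal C_{ji}$. By (7), the relation $\mathcal C_{ij}\neq0$ is symmetric in $i$ and $j$.

The connected components of this relation split $\mathcal C$ into a product of monoidal categories, each satisfying our hypotheses. We may therefore assume that the relation is connected.

**Step 2: $\Gamma$ is strongly connected.** Let $a\in\mathcal C_{ij}$ be simple. There is an edge $\mathbf 1_i\to a$, because $\mathbf 1_i\otimes a\cong a$. The evaluation $a\otimes a'\to\mathbf 1$ is nonzero and its source lies in $\mathcal C_{ii}$. Hence
$$\mathbf 1_i\text{ is a quotient of }a\otimes a',\tag{8}$$
and there is an edge $a\to\mathbf 1_i$.

Now let $0\ne X\in\mathcal C_{ij}$. The morphism $m^{X,\mathbf 1}_{\mathbf 1_i}$ is a direct summand of $m^{X,\mathbf 1}_{\mathbf 1}=\mathrm{id}$. Thus
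$$I^{X,\mathbf 1}(\mathbf 1_i)\cong X'\otimes\mathbf 1_i\cong X',$$
which is a nonzero object of $\mathcal C_{ji}$. So there is an edge from $\mathbf 1_i$ to a simple object of $\mathcal C_{ji}$, and from there an edge to $\mathbf 1_j$.

By the connectedness assumed in Step 1, $\Gamma$ is strongly connected. Proposition 3.3 therefore applies.

**Step 3: the flat objects form a rigid category.** Let $\mathcal F\subseteq\mathcal C$ be the full subcategory of flat objects. It contains $\mathbf 1$ and is closed under finite direct sums and tensor products. By Proposition 3.3, it is closed under subobjects and quotients, and it contains $X'$ for every $X\in\mathcal C$. Thus $\mathcal F$ is an abelian monoidal category of finite rank with semisimple unit, and all its objects are flat.

The monoidal category $\mathcal F$ is closed. Indeed, each $V\in\mathcal C$ has a largest flat subobject $tV$, and every morphism from a flat object to $V$ factors through $tV$. Applying $t$ to the two internal Homs of $\mathcal C$ gives those of $\mathcal F$.

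Let $\mathcal J$ be a nonzero Serre ideal of $\mathcal F$. It contains a simple object $a$. Since $a'\in\mathcal F$, it contains some $\mathbf 1_i$ by (8).

If $\mathbf 1_i\in\mathcal J$ and $0\neq X\in\mathcal C_{ij}$, then $X'\cong X'\otimes\mathbf 1_i$ lies in $\mathcal J$. So $\mathcal J$ contains a simple object of $\mathcal C_{ji}$, and hence contains $\mathbf 1_j$ by (8). By connectedness, $\mathbf 1\in\mathcal J$, so $\mathcal J=\mathcal F$.

Theorem B now shows that $\mathcal F$ is rigid. Its dual pairs are also dual pairs in $\mathcal C$.

**Step 4: every simple object lies in $\mathcal F$.** Let $S\in\mathcal C$ be simple. Since $S'\in\mathcal F$, there is a dual pair $(Z,S')$ with $Z\in\mathcal F$. By (1) and (7),
$$\operatorname{Hom}(S,Z)\cong\operatorname{Hom}(S\otimes S',\mathbf 1)\ne0.$$
So $S$ embeds in $Z$, and $S\in\mathcal F$.

**Step 5: every object lies in $\mathcal F$.** Let $X\in\mathcal C$ and let $c$ be simple. By Steps 3 and 4 there is a dual pair $(c,d)$. Using (1) twice, we get isomorphisms natural in $U\in\mathcal C$:
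$$\operatorname{Hom}(U,X'\otimes c)\cong\operatorname{Hom}(U\otimes d,X')\cong\operatorname{Hom}(X\otimes U\otimes d,\mathbf 1)\cong\operatorname{Hom}(X\otimes U,c).$$
Hence $X'\otimes c\cong[X,c]$.

The exact functor $X'\otimes-$ and the left exact functor $[X,-]$ therefore have the same matrix $M$. By Lemma 2.1,
$$\bigl|[X,X]\bigr|\le M|X|=|X'\otimes X|.$$
On the other hand, $m^{X,\mathbf 1}_X:X'\otimes X\to[X,X]$ is a monomorphism by Proposition 3.3(a). It is thus invertible, and $(X,X')$ is a dual pair by Lemma 3.1.

Since $X'\in\mathcal F$, there is also a dual pair $(Z,X')$ with $Z\in\mathcal F$. Uniqueness of duals gives $X\cong Z$. Therefore $\mathcal C=\mathcal F$, and $\mathcal C$ is rigid. ∎

## 6. Consequences

**Proof of Corollary C.**

(1) In an r-category, $X'\cong DX$, so condition 2 of Theorem A holds. A semisimple unit therefore implies rigidity. Rigidity implies exactness of $\otimes$. Exactness implies that the unit is semisimple, by Lemma 5.1.

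(2) The object $K\cong D\mathbf 1$ is simple. The natural isomorphisms
$$\operatorname{Hom}(X,K)\cong\operatorname{Hom}(\mathbf 1,DX)\cong\operatorname{Hom}(X,D^{-1}\mathbf 1)$$
show that $DK\cong\mathbf 1$. Consequently
$$\operatorname{Hom}(K\otimes Y,\mathbf 1)\cong\operatorname{Hom}(K\otimes K\otimes Y,K)\cong\operatorname{Hom}(Y,D(K\otimes K)).$$
Thus $K'\ne0$ if and only if $K\otimes K\neq0$.

In a rigid category, $K'\ne0$. Conversely, suppose $K'\neq0$, and let $S$ be simple. The evaluation $S\otimes DS\to K$ is nonzero, hence an epimorphism. So the composite
$$S\otimes DS\otimes K'\twoheadrightarrow K\otimes K'\longrightarrow\mathbf 1$$
is nonzero, and Theorem A applies. ∎

**Proof of Corollary D.** In both parts, necessity follows because the evaluation of a dualizable simple object maps onto $\mathbf 1$.

(1) The stated condition forces every nonzero Serre ideal to contain $\mathbf 1$. Apply Theorem B.

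(2) Let $J$ be the set of simple objects $c$ such that $\mathbf 1$ occurs in no $Y\otimes c\otimes Z$. Their direct sums form a tensor ideal. Let $\overline{\mathcal C}$ be the quotient of $\mathcal C$ by the morphisms that factor through this ideal.

The category $\overline{\mathcal C}$ is finite, semisimple and monoidal. Its simple objects are the simple objects outside $J$, with unchanged endomorphism rings. It is rigid by (1).

For a simple $S\notin J$, each of its two duals in $\overline{\mathcal C}$ is simple, so it is represented by a simple object $Y\notin J$. Lift the evaluation and coevaluation to $\mathcal C$. The zigzag identities still hold, because they are equations in $\operatorname{End}(S)$ and $\operatorname{End}(Y)$. ∎

Two known theorems, originally proved by different methods, also follow.

**Vertex operator algebras.** Let $V$ be a simple, nonnegatively graded, $C_2$-cofinite vertex operator algebra. Its grading-restricted generalized modules form a finite Grothendieck–Verdier category, whose dualizing object $K$ is the contragredient of $V$ (see [H2], [ALSW] and [WY, §3]). By Corollary C, this category is rigid exactly when $K\boxtimes K\ne0$. For $K\cong V$ this recovers the rigidity assertion of [M, Theorem 1.3], without using the braiding. A related criterion for invertibility of $K$ appears in [WY]. We do not determine whether $K\boxtimes K\ne0$ for every such $V$.

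**Simple algebras.** Let $A$ be a simple algebra in a finite tensor category, and consider its category of bimodules under $\otimes_A$. The unit is simple, and each bimodule $M$ is a quotient of the flat bimodule $A\otimes M\otimes A$.

If $M\neq0$, the left action gives an algebra map $A\to M\otimes M^*$, which is a monomorphism by simplicity. So $A\otimes A$ is a sub-bimodule of $M\otimes_A(A\otimes M^*\otimes A)$. Since $A\otimes A$ maps onto $A$, every nonzero Serre ideal contains the unit. Theorem B shows that the bimodule category is rigid. This is a form of the Etingof–Ostrik conjecture on exact algebras, proved by Coulembier, Stroiński and Zorman [CSZ].

## 7. The hypotheses are needed

1. **Finite rank.** The category of crystals of a simple Lie algebra is semisimple and weakly rigid, with simple unit, but it is not rigid [Cr, Proposition 2F.6].

2. **Semisimple unit.** Finite-dimensional modules over $R=k[x]/(x^2)$ form an r-category under $\otimes_R$. Every object is a quotient of a flat one, and there are no nontrivial Serre ideals. The tensor product is not exact, so the category is not rigid.

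3. **The condition $K\otimes K\ne0$.** Take finite-dimensional vector spaces graded in degrees $0$ and $1$, with the graded tensor product truncated above degree $1$. This is a semisimple Grothendieck–Verdier category with simple unit. Its dualizing object $K$ is the line in degree $1$, and $K\otimes K=0$.

4. **Flat objects in Theorem B.** Let $\mathcal P$ be the $k$-linear category with objects $\mathbf 1$ and $P$ whose morphisms have a basis consisting of the two identities and one arrow $i:\mathbf 1\to P$. Make it strict monoidal with unit $\mathbf 1$ by setting
$$P\otimes P=P,\qquad i\otimes\mathrm{id}_P=\mathrm{id}_P\otimes i=0,\qquad i\otimes i=0.$$
Extend this product right exactly to finite-dimensional presheaves on $\mathcal P$. The simple objects are $\mathbf 1$ and $L=\operatorname{coker}i$. The object $L\otimes P\cong P$ contains $\mathbf 1$, so there are no nontrivial Serre ideals. However, $i$ is a monomorphism and $i\otimes\mathrm{id}_P=0$. The tensor product is therefore not exact, and the category is not rigid.
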